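# SHAFAREVICH FINITENESS AWAY FROM WAHL DEGENERATIONS VIA THE MONODROMY OF CYCLIC COVERS

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the smooth surfaces of degree $d\ge5$ in $\mathbb P^3$ over a number field with good reduction outside a finite set $S$ of places. We prove that only finitely many of them avoid, at the places of $S$, a given neighbourhood of the stable limits with Wahl singularities. For quintics, only limits birational to elliptic surfaces have to be avoided. We also prove a version for hypersurfaces of general type in every dimension. The main ingredient is a degeneration theorem: if a boundary divisor carries the full monodromy of one eigenspace of the cyclic cover, then the limit along it is log terminal.

## 1. Introduction

Let $k\subset\mathbb C$ be a number field and $S$ a finite set of places containing the archimedean ones. A smooth hypersurface $X\subset\mathbb P^n_k$ has *good reduction outside $S$* if, for each $v\notin S$, it is linearly isomorphic to the generic fiber of a smooth hypersurface over the local ring at $v$. The *Shafarevich conjecture* for hypersurfaces [21] predicts that in each degree there are finitely many such $X$ up to linear isomorphism. The moduli space $M$ of smooth hypersurfaces is affine, so an infinite sequence of them would have to approach its boundary at some place of $S$.

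We show that such a sequence must approach one specific part of the boundary. Here is the case of surfaces of our main result, Theorem 2.1. A *Wahl singularity* is a quotient singularity $\frac1{m^2}(1,ma-1)$ with $m\ge2$ and $(a,m)=1$. For $n=3$ and $d\ge5$, let $\overline M$ be the normalization of the closure of $M$ in the moduli space of stable surfaces [25]. Let $W\subset\overline M$ be the Zariski closure of the set of singular normal surfaces with only Wahl singularities. If $d=5$, keep only those birational to an elliptic surface.

**Theorem 1.1.** For each $v\in S$, let $\Omega_v\subset\overline M(k_v)$ be an open neighbourhood of $W(k_v)$. Up to linear isomorphism, only finitely many smooth surfaces of degree $d$ in $\mathbb P^3_k$ have good reduction outside $S$ and lie outside $\Omega_v$ for all $v\in S$.

The surfaces are free to approach any boundary point off $W$, however singular or reducible the corresponding limit is.

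**Corollary 1.2.** The Shafarevich conjecture holds, over every number field, for the members of any closed subvariety of $M$ whose closure does not meet $W$.

The conjecture is known for plane curves by Faltings [15], and for quartic surfaces and cubic fourfolds by André [2]. Javanpeykar and Loughran [21] proved it in Hodge level at most one and for sextic surfaces. Lawrence and Venkatesh [26] proved non-density over $\mathbb Q$ when $n$ is large and $d$ is large in terms of $n$. This does not apply to surfaces. Ellenberg, Lawrence and Venkatesh [13] proved that the number of integral points grows more slowly than any power of the height.

The stable limits include smooth surfaces that are not hypersurfaces [19, 8], and quintics with a $\frac14(1,1)$ point [27, 12]. Neither kind enters the definition of $W$. We do not, however, prove the full conjecture. The condition at $W$ remains, and $W$ is nonempty at least for odd $d\ge7$, by [12]. In the terminology of subsection 2.3, the conjecture for all surfaces in $\mathbb P^3$ would follow from a positive answer to this question over $\mathbb C$.

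**Question 1.1.** Is a boundary divisor always split when the limit along it has Wahl singularities?

**Strategy of the proof:** Let $Z$ be a subvariety of $M$ with dense integral points. If a boundary divisor of $Z$ breaks into many components in étale covers, the subspace theorem controls the approach to it. This idea is due to Corvaja–Zannier [9] and Faltings [16]; see also [1]. We derive the form we need from Ru–Vojta [28] and claim no novelty for it. The work lies in the divisors that do not break up, since $Z$ is arbitrary and its monodromy group is unknown.

As Carlson and Toledo did in [7], we use the monodromy of the cyclic cover of $\mathbb P^n$ branched along $X$. One eigenspace contains a single holomorphic $n$-form $\eta$. If the divisor does not break up, the class of $\eta$ on *every* nearby fiber can be supported away from the singularities of the limit. A vanishing theorem then bounds the Kodaira–Spencer class. This gives a differential inequality for the volume of $X$, and the limit is log terminal. For surfaces, divisor classes on the limit also persist to the nearby fibers. We contradict this using Noether's bound for linear series on plane curves.

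**Organisation of the paper:** In Section 2 we state the main result and construct the limit along a non-split divisor. In Section 3 we determine its singularities. In Section 4 we give the Diophantine argument and finish the proof.

**Notation:**

- We fix $n\ge3$ and $d\ge n+2$, and put $s=(n+1)/d<1$.
- $\Delta$ is a small disc in a smooth complex algebraic curve, with coordinate $t$, and $\Delta^*=\Delta-\{0\}$. We shrink $\Delta$ freely.
- The terms klt, plt, dlt and lc are as in [24].

## 2. Geometric Constructions from Hypersurfaces

2.1. **Set up and statement of the main result.** A *degeneration* is an algebraic family of smooth hypersurfaces $X_t\subset\mathbb P^n$ of degree $d$ over $\Delta^*$ that has no limit in $M$. A *klt model* of it is, after a finite base change, a flat projective extension $(\mathcal Y,\mathcal X)\to\Delta$ of the pairs $(\mathbb P^n,X_t)$, with special fiber $(Y,X)$, such that:

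- $\mathcal X$ is $\mathbb Q$-Cartier and relatively ample;
- $K_{\mathcal Y}+s\mathcal X\sim_{\mathbb Q}0$;
- $(\mathcal Y,s\mathcal X+Y)$ is plt.

Then $Y$ is a klt Fano variety, and $(Y,X)$ is the limit considered by Hacking [17] and DeVleming [12].

We call a degeneration *exceptional* if it has a klt model satisfying all of the following.

1. $X$ is normal and klt, and $Y\not\simeq\mathbb P^n$.
2. If $n=3$, then $X$ is singular and has only Wahl singularities.
3. If $(n,d)=(3,5)$, then $X$ is birational to an elliptic surface.

Let $M'\subset M_k$ be a closed subvariety and $\overline{M'}$ any projective compactification of it. Let $W'\subset\overline{M'}$ be the smallest $k$-closed subset containing the limits of all exceptional degenerations in $M'$.

**Theorem 2.1.** For each $v\in S$, let $\Omega_v\subset\overline{M'}(k_v)$ be an open neighbourhood of $W'(k_v)$. Up to linear isomorphism, there are only finitely many smooth hypersurfaces of degree $d$ in $\mathbb P^n_k$ with good reduction outside $S$ whose moduli point lies in $M'$ and outside every $\Omega_v$.

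In particular, the Shafarevich conjecture holds for $M'$ if $M'$ contains no exceptional degeneration.

2.2. **The cyclic cover.** Let $X=\{f=0\}$ be smooth, and let $B=\{f=1\}\subset\mathbb C^{n+1}$. Its projective closure $\overline B$ is the cyclic cover of degree $d$ of $\mathbb P^n$ branched along $X$. Put
$$\eta=\sum_i(-1)^ix_i\,dx_0\wedge\dots\wedge\widehat{dx_i}\wedge\dots\wedge dx_n\Big|_B .$$
We also view $\eta$ as a multivalued form on $\mathbb P^n$ with divisor $-sX$.

Let $V\subset H^n(\overline B,\mathbb C)$ be the eigenspace on which $\zeta\in\mu_d$ acts by $\zeta^{n+1}$. This character is nontrivial, so $V$ is also the corresponding eigenspace of $H^n(B)$ and of $H^n_c(B)$. By the Hodge theory of cyclic covers [14], $V$ is the $n$-th hypercohomology of a complex with terms
$$\Omega^p_{\mathbb P^n}(\log X)(-K_{\mathbb P^n}-X)=\wedge^{n-p}T_{\mathbb P^n}(-\log X).\tag{1}$$
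Here a polyvector field $\xi$ stands for the form $\iota_\xi\eta$. The Hodge filtration is induced by truncation, and its spectral sequence degenerates. In particular,
$$F^nV=\mathbb C\eta .$$

An isomorphism of hypersurfaces lifts to $B$, uniquely up to $\mu_d$, and $\mu_d$ acts on $V$ by scalars. So $\operatorname{End}V$ is a local system, with an integral structure, on the base of any family of smooth hypersurfaces.

2.3. **The limit along a non-split divisor.** Let $\overline Z$ be a smooth complex projective variety and $Z$ the complement of a simple normal crossing divisor. A component $D$ of that divisor is *split* if the number of components over $D$, in the normalizations of $\overline Z$ in connected finite étale covers of $Z$, is unbounded.

Let $\pi_D$ be the fundamental group of a punctured tubular neighbourhood of the part of $D$ off the other components.

**Lemma 2.2.** If $D$ is not split, then in any integral representation of $\pi_1(Z)$ the images of $\pi_D$ and $\pi_1(Z)$ have Zariski closures with the same identity component.

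*Proof.* In a Galois cover, the number of components over $D$ is the index of the image of $\pi_D$ in the Galois group. Apply this to the representation modulo $\ell^j$ for all $j$. The $\ell$-adic closure of the image of $\pi_D$ then has finite index in that of $\pi_1(Z)$. The same follows for the Zariski closures. $\square$

Given a klt model, let $\mathcal Y^\circ$ be the smooth locus of $\mathcal Y\to\Delta$ minus $\mathcal X$. Let $H$ be the closure of a hyperplane. Since $Y$ is irreducible and principal, we have $\mathcal X\sim dH$ and $K_{\mathcal Y}\sim-(n+1)H$.

After a base change, we multiply $f$ by a power of $t^d$ so that it becomes a section of $\mathcal O(dH)$ with divisor $\mathcal X$. This does not change $V$. The covers $B_t$ then extend to an étale $\mu_d$-cover $\mathcal B\to\mathcal Y^\circ$, which is open in the projective family $\overline{\mathcal B}=\operatorname{Spec}\bigoplus_{j=0}^{d-1}\mathcal O(-jH)$.

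We multiply $\eta$ by a power of $t$ so that it is a nowhere vanishing relative form on $\mathcal B$. Since $\mathcal B\to\Delta$ is a submersion, a compactly supported class on $\mathcal B_0$ defines a flat class on the nearby fibers.

**Proposition 2.3.** Suppose that $Z$ carries a family of smooth hypersurfaces, that $Z\to M$ has a pole along $D$, and that $D$ is not split. Then through a very general point of $D$ there is a degeneration having a klt model with the following properties.

**(P1)** There are eigenclasses $\gamma_i\in H^n_c(\mathcal B_0,\mathbb C)$ and holomorphic functions $a_i$ on $\Delta$ such that $\eta_t=\sum_ia_i(t)\gamma_i$ in $V_t$ for all $t\ne0$.

**(P2)** If $n=3$ and $X$ is klt, then the vanishing cycles in $H^2(X_t,\mathbb Z)$ are algebraic. So are the images in $H^2(X_t,\mathbb Z)$ of the classes of Cartier divisors on $X$.

*Proof.* Take a generically finite cover $Z'$ of an open subset of $Z$, with a smooth boundary divisor $D'$ dominating $D$. We may arrange that:

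- the family is defined by a form $f$;
- the algebraic monodromy groups of $V$ and of $H^{n-1}(X_t)$ are connected, and the local monodromies around $D'$ are unipotent;
- the family of pairs has a semistable model over the generic point of $D'$.

These groups are reductive [10]. The image of $\pi_{D'}$ has finite index in $\pi_D$, even after shrinking $D'$. Lemma 2.2, applied to $\operatorname{End}V$ and to $H^{n-1}(X_t)$, therefore gives:

$(*)$ *A subspace of $V$ or $H^{n-1}(X_t)$ stable under a finite index subgroup of $\pi_{D'}$ is stable under $\pi_1(Z')$. The same holds for fixed vectors of $H^{n-1}(X_t)$.*

Let $\mathrm N$ be the logarithm of either local monodromy. By $(*)$, its kernel is a sub-local system, so it has an invariant complement. The nilpotent operator $\mathrm N$ is injective on this complement. Hence $\mathrm N=0$, and both variations of Hodge structure extend across $D'$.

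*The model.* We argue as for Calabi–Yau degenerations at finite distance [31]. Run the relative $(K+s\mathcal X)$-minimal model program on the semistable model. This is possible by [4], because $\mathcal X$ is relatively big. On the output, $K+s\mathcal X$ is nef and equivalent to a vertical divisor, so it is $\mathbb Q$-trivial near the generic point of $D'$. Together with the fiber over $D'$, the pair is dlt.

Restrict to a general transversal disc. Choose $c\in\mathbb Q$ so that $t^c\eta$ has no vertical zeros or poles. The integral $\int|t^c\eta_t|^2$ is bounded away from zero and is $O(|\log|t||^n)$. It is unbounded if two components of the special fiber meet; see [5].

On the other hand, $\eta$ is then a meromorphic section of a variation that extends across $0$. Its norm is thus comparable to a power of $|t|$. So the integral is bounded, and the special fiber is irreducible. The relative canonical model of $K+(s+\epsilon)\mathcal X$ now restricts to a klt model on a general transversal disc. We normalize $f$ and $\eta$ as above.

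*Proof of* (P1). By [11, 1.13], $V=\bigoplus T_i\otimes A_i$, where the $T_i$ are irreducible complex variations of Hodge structure and the $A_i$ are constant Hodge structures. Since $F^nV$ has rank one, $\eta$ is a section of a single irreducible sub-local system $T$.

Let $I\subset V$ be the image of the eigenspace of $H^n_c(\mathcal B_0)$. After shrinking $D'$, these subspaces form a local system on $D'$. By $(*)$, $I$ is a sub-local system of $V$ on $Z'$.

The form $\eta|_{\mathcal B_0}$ is square integrable because $(Y,sX)$ is klt. It extends holomorphically to a smooth compactification of $\mathcal B_0$, and its class lifts to an eigenclass $\gamma\in F^nH^n_c(\mathcal B_0)$. The maps
$$H^n_c(\mathcal B_0)\to H^n(\overline{\mathcal B}_0)\to H^n_{\lim}$$
are morphisms of mixed Hodge structures [30]. So the image of $\gamma$ lies in the limit of $F^nV$, which is contained in $T$. This image is nonzero, since its cup product with $\overline{\eta_t}$ tends to $\int_{\mathcal B_0}\eta\wedge\overline\eta\ne0$.

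Thus $T\cap I\ne0$, and so $T\subset I$. The coordinates of $\eta$ in a flat basis of $I$ are holomorphic at $0$, because its norm is bounded.

*Proof of* (P2). As $X$ has quotient singularities, $H^2(X)$ embeds in $H^2_{\lim}$ as a Hodge substructure with the same $h^{2,0}$. The vanishing cycles are orthogonal to it. So all the classes in question have type $(1,1)$ in the limit.

They also have finite orbits under $\pi_{D'}$. Indeed, the vanishing cycles span an invariant definite lattice, and a divisor class on a very general fiber is defined over a generically finite cover of $D'$. By $(*)$, they are flat sections on $Z'$. By the theorem of the fixed part [10], they have type $(1,1)$ everywhere. $\square$

## 3. Singularities of the Limit

In this section $(\mathcal Y,\mathcal X)$ is a klt model of a degeneration satisfying (P1) and (P2). We prove that the degeneration is exceptional.

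3.1. **A bound on the Kodaira–Spencer class.** Let $\pi:\mathcal Y'\to\mathcal Y$ be a log resolution of $(\mathcal Y,\mathcal X+Y)$. We choose it to be an isomorphism over $\Delta^*$ and over $\mathcal Y^\circ$, and to carry an effective exceptional divisor $G$ with $-G$ relatively ample.

Let $Y'=\pi^*Y$, let $E=\sum E_j$ be its support, and let $\mathcal X'$ be the strict transform of $\mathcal X$. Put
$$J=E+\mathcal X',\qquad A=K_{\mathcal Y}+\mathcal X,\qquad \Psi=K_{\mathcal Y'}+J-\pi^*(A+Y)=\sum\psi_jE_j .$$
The divisor $A\sim_{\mathbb Q}(1-s)\mathcal X$ is relatively ample.

Write $\Omega^p=\Omega^p_{\mathcal Y'/\Delta}(\log J)$, and let $\Theta$ be the dual of $\Omega^1$. Define
$$\mathcal D^p=\Omega^p(-\lceil\pi^*A\rceil)=\wedge^{n-p}\Theta\,(\lfloor\Psi\rfloor).$$
Locally, $\eta$ is a logarithmic volume form times a monomial with rational exponents. So the identification $\xi\mapsto\iota_\xi\eta$ makes $\mathcal D^\bullet$ an $\mathcal O_\Delta$-linear complex extending (1).

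We use the following vanishing theorem [3, §2.1]. Let $J$ be a simple normal crossing divisor on a smooth variety of dimension $m$, projective over a base. Let $L$ be a relatively ample $\mathbb Q$-divisor, and let $J_0$ be an integral divisor with $\lceil L\rceil-L\le J_0\le J$. Then the $q$-th direct image of the sheaf of absolute logarithmic $p$-forms twisted by $\lceil L\rceil-J_0$ vanishes for $p+q>m$. By relative GAGA, we may apply this over $\Delta$.

**Lemma 3.1.**

(a) The $\mathcal O_\Delta$-module $\mathbb H^n(\mathcal Y',\mathcal D^{\le n-2})$ has no $t$-torsion.

(b) If $l\ge1$ and $l\mathcal X$ is Cartier, then $H^1(\mathcal Y',\mathcal O(\lfloor\Psi\rfloor+l\pi^*\mathcal X))=0$.

*Proof.* (a) Take $L=\pi^*A-\epsilon G$ and $J_0=J$. The exact sequences
$$0\to\Omega^p\xrightarrow{\ \wedge dt/t\ }\Omega^{p+1}_{\mathcal Y'}(\log J)\to\Omega^{p+1}\to0$$
and descending induction on $p$ give $H^q(\Omega^p(\lceil\pi^*A\rceil-J))=0$ for $p+q>n$. The same vanishing follows on $Y'$.

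The dualizing sheaf of $Y'$ is $\Omega^n(-J)|_{Y'}$. By Serre duality, $H^q(Y',\mathcal D^p|_{Y'})=0$ for $p+q<n$. Hence $\mathbb H^{n-1}(\mathcal D^{\le n-2}/t)=0$, which proves (a).

(b) Take $L=\pi^*(l\mathcal X-A)+\epsilon Y'-\epsilon'G$ with $0<\epsilon'\ll\epsilon\ll1$, together with $J_0=E$ and $p=n+1$. $\square$

**Lemma 3.2.** There is a $C^\infty$ vector field $w$ of type $(1,0)$ on $\mathcal Y'-E$ with the following properties.

- It lifts $\partial_t$, is logarithmic along $\mathcal X'$, and has a pole of finite order along $E$.
- $\bar\partial w$ extends to a smooth $(0,1)$-form with values in $\Theta(\lfloor\Psi\rfloor)$.
- The divergence $\operatorname{div}w$ with respect to $\eta\wedge dt$ extends to a smooth section of $\mathcal O(\lfloor\Psi\rfloor)$.

*Proof.* The classes $\gamma_i$ have supports in $\mathcal Y^\circ$ that are proper over $\Delta$. Extension by zero therefore defines
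$$\theta=\sum a_i'(t)\gamma_i\in\mathbb H^n(\mathcal Y',\mathcal D^\bullet).$$
Over $\Delta^*$, this class is $\nabla_{\partial_t}\eta$ by (P1), so it lies in $F^{n-1}V$. Its image in $\mathbb H^n(\mathcal D^{\le n-2})$ is thus torsion, and it vanishes by Lemma 3.1(a).

So $\theta$ comes from a Dolbeault cocycle $(\kappa,\alpha)$ for $\mathcal D^{\ge n-1}$. Here $\kappa$ is a $(0,1)$-form with values in $\mathcal D^{n-1}$, and $\alpha$ is a smooth section of $\mathcal D^n$.

Let $tw_0$ be a smooth logarithmic lift of $t\partial_t$. With the usual signs, $(\bar\partial w_0,\operatorname{div}w_0)$ also represents $\nabla_{\partial_t}\eta$ over $\Delta^*$. There, $\mathbb H^n(\mathcal D^{\ge n-1})$ injects into $V$. Hence the difference of the two cocycles, multiplied by some power $t^e$, is the coboundary of a smooth section $\xi$ of $\mathcal D^{n-1}$. Take $w=w_0+t^{-e}\xi$. $\square$

3.2. **The volume of the hypersurface.**

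**Proposition 3.3.** $X$ is normal and klt, and $K_{\mathcal X}=A|_{\mathcal X}$.

*Proof.* Choose $l$ so that $l\mathcal X$ is relatively very ample. Choose a basis $u_0=1,u_1,\dots,u_r$ of $H^0(\mathcal Y,\mathcal O(l\mathcal X))$, viewed as meromorphic functions.

The form $(\bar\partial w)(u_i)$ is $\bar\partial$-closed and smooth with values in $\mathcal O(\lfloor\Psi\rfloor+l\pi^*\mathcal X)$. By Lemma 3.1(b),
$$w(u_i)=q_i+\sigma_i,\tag{2}$$
where $\sigma_i$ is a smooth section of that bundle and $q_i\in\sum_j\mathcal O_\Delta[1/t]\,u_j$.

We claim that the coefficients of the $q_i$ have no poles. Otherwise, let $e\ge1$ be the largest order of a pole. On $\mathcal Y^\circ$ the $\sigma_i$ are smooth, and the $u_i$ contain local fiber coordinates. So $t^ew$ restricts to a nonzero holomorphic vector field on $Y\cap\mathcal Y^\circ$ that preserves the span of the $u_j$.

This field is the restriction of an affine vector field on $\mathbb C^r$. It therefore generates a one-parameter group of automorphisms of $(Y,X)$. But $(Y,(s+\epsilon)X)$ is klt with ample log canonical divisor, so its automorphism group is finite. This proves the claim.

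Put $\|f\|^2=(\sum|u_i|^2)^{-1/l}$. The measure $|\eta_t|^2\|f\|^{2s-2}$ has a logarithmic pole along $X_t$. Let $\mu_t$ be its residue, and put $m(t)=\int_{X_t}\mu_t$.

Let $\rho=\prod\|z_j\|^{\psi_j}$, where $z_j$ is the canonical section of $\mathcal O(E_j)$. Then $\mu_t$ is comparable to $\rho^2\lambda_t$, where $\lambda_t$ is a relative logarithmic volume form on $\mathcal X'$. The total mass of $\lambda_t$ is $O(|\log|t||^{n-1})$.

Since $w$ is tangent to $\mathcal X$,
$$\partial_tm=\int_{X_t}\Big(\operatorname{div}w+\frac{1-s}{l}\cdot\frac{\sum\bar u_i\,w(u_i)}{\sum|u_i|^2}\Big)\mu_t .$$
By Lemma 3.2, equation (2) and the claim, the bracket is $O(1+\rho^{-1})$. The Cauchy–Schwarz inequality gives
$$|\partial_tm|\le C\big(m+m^{1/2}\,|\log|t||^{(n-1)/2}\big).$$
Powers of $\log|t|$ are integrable along rays. By Gronwall's inequality for $m^{1/2}$, the function $m$ is bounded near $0$.

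Consider the components of $E|_{\mathcal X'}$. One with $\psi_j<0$ would make $m$ grow like a negative power of $|t|$. Two intersecting ones with $\psi_j=0$ would make it grow at least like $|\log|t||$. So all of them have $\psi_j\ge0$, and those with $\psi_j=0$ are disjoint.

By inversion of adjunction [23], $(\mathcal Y,\mathcal X+Y)$ is lc. As $Y$ is Cartier, it follows that $(\mathcal Y,\mathcal X)$ is plt, that $\mathcal X$ is normal with trivial different, and that $X$ is reduced.

The fiber $X$ is connected. By the connectedness theorem [24, 5.48], the union of the components with $\psi_j=0$ is then connected, so there is only one. Thus $(\mathcal X,X)$ is plt, and $X$ is normal and klt. $\square$

3.3. **The ambient space.**

**Proposition 3.4.** $Y\not\simeq\mathbb P^n$.

*Proof.* Otherwise $\mathcal Y=\mathbb P^n\times\Delta$ and $f\in\mathcal O_\Delta[x]$. Put $\nu=(n+1)(d-2)$. For a form $P$, let $\operatorname{Res}P$ be the Grothendieck residue of $P\,dx/(\partial_0f\cdots\partial_nf)$, defined for $t\ne0$. It vanishes on the Jacobian ideal, and it vanishes unless $\deg P=\nu$.

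In degree $\nu$, the formula of Carlson and Griffiths [6], applied to $\overline B_t$, shows that $\operatorname{Res}P$ is a fixed nonzero multiple of the cup product of $\eta_t$ and $P\eta_t$. By (P1), this product equals
$$\sum a_i(t)\int_{B_t}\gamma_i\wedge P\eta_t ,$$
which is holomorphic at $t=0$. So $\operatorname{Res}$ maps $\mathcal O_\Delta[x]$ to $\mathcal O_\Delta$.

We now use the Bezoutian, as in [29]. Write $\partial_if(x)-\partial_if(y)=\sum_jh_{ij}(x,y)(x_j-y_j)$ with $h_{ij}$ homogeneous. By Cramer's rule,
$$P(x)\det h\equiv P(y)\det h\pmod{\partial f(x),\ \partial f(y)}.$$
Apply $\operatorname{Res}$ in the variables $y$. The residue of $\det h$ is $1$. If $\deg P>\nu$, the residue of the right side is $0$.

Hence every form of degree greater than $\nu$ lies in the Jacobian ideal of $f$ in $\mathcal O_\Delta[x]$. So $X$ is a smooth hypersurface, contrary to the definition of a degeneration. $\square$

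3.4. **Divisor classes on surfaces.** From now to the end of this section, $n=3$.

**Lemma 3.5.** Let $L$ be a divisor class on a smooth surface of degree $d\ge5$ in $\mathbb P^3$, and put $a=L\cdot H$.

(a) If $0<a<d$, then $L^2\le-a(d-1-a)$.

(b) If $a=0$ and $L\ne0$, then $L^2\le-6$.

*Proof.* Let $C$ be a general plane section, and put $\epsilon_i=h^0(C,L+iH)-h^0(C,iH)$. Restriction to $C$ bounds $h^0(L+jH)$ by $\sum_{i\le j}h^0(C,L+iH)$, with equality when $L=0$. For $j\gg0$, Riemann–Roch gives
$$\tfrac12L^2+ja-\tfrac12(d-4)a\le\sum_{i=0}^j\epsilon_i .$$

Noether's theorem [18, Theorem 2.1] says that a divisor of degree $id+a$ on $C$, with $0\le a<d$ and $0\le i\le d-4$, has at most $\binom{i+2}2+\max(0,i+2+a-d)$ independent sections. Together with Riemann–Roch on $C$, this gives
$$\epsilon_i\le\min\big(a,\max(0,i+2+a-d)\big)\qquad\text{for all }i\ge0 .$$
The sum is therefore at most $\frac12a(a+1)+a(j-d+2)$, which proves (a).

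For (b), first note that $L|_C$ is nontrivial. Otherwise $L$ would be pulled back from the base of a Lefschetz pencil, since the members of such a pencil are integral. It would then be trivial, being trivial on an exceptional section.

Hence $\epsilon_0=\epsilon_{d-3}=-1$. Also $\epsilon_1\le-1$, since $C$ has a unique $g^2_d$. All other $\epsilon_i$ are at most $0$. $\square$

By (P2), these inequalities apply to Cartier divisors on $X$ and to vanishing cycles.

**Proposition 3.6.** $X$ is singular and has only Wahl singularities.

*Proof.* By Proposition 3.3, $\mathcal X$ is a $\mathbb Q$-Gorenstein smoothing of a klt surface. By [25], each singularity of $X$ is a rational double point or has the form $\frac1{em^2}(1,ema-1)$. Unless it is a Wahl singularity, it has a vanishing cycle of square $-2$ and degree $0$. This contradicts Lemma 3.5(b).

It remains to exclude the case that $X$ is smooth. In that case, Lemma 3.5(a) implies:

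$(**)$ *Every curve that moves in $X$ has degree at least $d-1$.*

A basis of $H^0(\mathcal Y,\mathcal O(H))$ defines a birational map $\mathcal Y\dashrightarrow\mathbb P^3\times\Delta$. Let $\Sigma$ be the image of $Y$. If $\Sigma=\mathbb P^3$, the map is an isomorphism in codimension one that preserves an ample class. It is then an isomorphism, contrary to Proposition 3.4. So $\Sigma\ne\mathbb P^3$.

The basis stays linearly independent on $X$, so the image of $X$ is nondegenerate. If this image is a curve, the components of the general fiber have degree at most $d/3$, contrary to $(**)$. Thus $\Sigma$ is a surface, and $X$ maps onto it with some degree $\delta$. Since $Y$ is rationally connected [32], $\Sigma$ is rational. Since $X$ is of general type, $\delta\ge2$. Also $\delta\deg\Sigma\le d$.

We next bound $\deg\Sigma$. Let $f'$ be a primitive equation of the family in $\mathbb P^3\times\Delta$, and compare the two log Calabi–Yau pairs
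$$(\mathbb P^3\times\Delta,\ s\{f'=0\}+\mathbb P^3\times0)\qquad\text{and}\qquad(\mathcal Y,\ s\mathcal X+Y).$$
Their log discrepancies differ by a constant multiple of the order of $t$. The divisor $\mathbb P^3\times0$ has log discrepancy zero for the first pair and positive log discrepancy for the second. So $Y$ has negative log discrepancy for the first. By inversion of adjunction, $\Sigma$ occurs in $\{f'|_{t=0}=0\}$ with multiplicity greater than $1/s=d/4$. Hence $\deg\Sigma\le3$.

If $\Sigma$ is a quadric or a non-normal cubic, its normalization is a rational normal scroll. Its hyperplane class is then a sum of two moving classes. One of them has degree at most $d/2$ on $X$, contrary to $(**)$.

So $\Sigma$ is a cubic with rational double points, and $d\ge6$. Let $N$ be the hyperplane class on its minimal resolution. For a class $L$ on this resolution, let $L_X$ be its pullback to $X$ under the rational map. Then $L_X^2\ge\delta L^2$ and $H\cdot N_X\le d$.

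Let $R$ be a root, so that $R^2=-2$ and $R\cdot N=0$. By Riemann–Roch, $h^0(N\pm R)\ge3$. So $(**)$ gives $H\cdot(N\pm R)_X\ge d-1$, and hence $|H\cdot R_X|\le1$.

If equality held, Lemma 3.5(a) would give $d-2\le2\delta\le2d/3$. This forces $d=6$ and $\delta=2$. But then $|H|$ is base point free on $X$, and $H\cdot R_X=0$. So $H\cdot R_X=0$ for every root.

Now let $C$ be the class of a pencil of conics. Then $3C-2N$ lies in the root lattice, so $H\cdot C_X\le2d/3$. This contradicts $(**)$. $\square$

**Proposition 3.7.** If $d=5$, then $X$ is birational to an elliptic surface.

*Proof.* Let $\tilde X$ be the minimal resolution, and let $K$ be the pullback of $K_X=H$. We have $K^2=5$ and $p_g(\tilde X)=4$. So it suffices to show that $\tilde X$ is not of general type.

Suppose it is, and write
$$K=K_{\tilde X}+\sum b_j\Gamma_j,\qquad K_{\tilde X}=N+R .$$
Here the $\Gamma_j$ are the exceptional curves over $X$, and $0<b_j<1$. The class $N$ is the pullback of the canonical class of the minimal model, and $R\ge0$ is exceptional over that model. Then
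$$5=N^2+\sum b_j\,N\cdot\Gamma_j+K\cdot R.\tag{3}$$

Noether's inequality gives $N^2\ge4$. If $N^2=5$, the Hodge index theorem gives $K\equiv N$, contrary to Proposition 3.6. So $N^2=4$.

By Horikawa [20], the canonical model of $\tilde X$ is a double cover $z^2=g_6$ of a quadric $Q\subset\mathbb P^3$. Moreover, $\tilde X\to Q$ factors through a morphism $h$ to the minimal resolution $\mathbb F_0$ or $\mathbb F_2$ of $Q$.

We have $h^0(2K_X)\ge10>9=h^0(2N)$. So some bicanonical form on $X$ has a pole on the canonical model. Its poles are simple and lie on curves $\Gamma_j$ with $b_j\ge\frac12$.

The polar divisor has degree at least two. Otherwise it lies over a line. Write the form as $\alpha+\beta z$. Then $\beta$ is a section of $\mathcal O_Q(-1)$ with at most a simple pole along that line, so $\beta=0$. But the polar divisor of the pullback of $\alpha$ has even degree, a contradiction.

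Thus $\sum b_jN\cdot\Gamma_j\ge1$, and (3) gives $K\cdot R=0$. No $(-1)$-curve is contracted to $X$, so $R=0$. For Wahl singularities, $K^2-K_{\tilde X}^2$ is the number of exceptional curves. Hence there is exactly one, say $\Gamma$, with $\Gamma^2=-4$ and $N\cdot\Gamma=2$. There are two cases.

- If $\Gamma$ maps to a line in $Q$, the pullback under $h$ of the ruling containing that line has square $0$ and degree $2$.
- If $\Gamma$ maps to a conic, take the class of square $-2$ orthogonal to the hyperplane class. Its pullback has square $-4$ and degree $0$.

In both cases the class is orthogonal to $\Gamma$, so it descends to a Cartier class on $X$. This contradicts Lemma 3.5. $\square$

## 4. Proof of the Main Result

4.1. **A criterion of non-density.** For a big divisor $L$ and an effective Cartier divisor $D$ on a projective variety, put
$$\beta(L,D)=\liminf_{m\to\infty}\frac{\sum_{j\ge1}h^0(mL-jD)}{m\,h^0(mL)} .$$
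Write $m_S$ for the proximity function and $h$ for the height. The General Theorem of Ru and Vojta [28] concerns effective Cartier divisors $D_i$ that intersect properly. It says that, for each $\epsilon>0$,
$$\sum_i\beta(L,D_i)\,m_S(x,D_i)\le(1+\epsilon)\,h_L(x)$$
for all rational points $x$ outside a proper closed subset.

**Proposition 4.1.** Let $\overline Z$ be a smooth projective variety of dimension $q\ge1$ over $k$. Let $L=\sum c_iD_i$, with all $c_i>0$, be a nef and big divisor with simple normal crossing support and geometrically irreducible components. Let $\mathcal R$ be a set of $S$-integral points on $Z=\overline Z-\bigcup D_i$. If $h_{D_i}$ is bounded on $\mathcal R$ for every non-split $D_i$, then $\mathcal R$ is not Zariski dense.

*Proof.* Fix an integer $b>4\max c_i$. Given $r$, take a Galois étale cover of $Z$ with at least $r$ components over each split $D_i$. Let $\phi:\overline Z'\to\overline Z$ be the normalization in this cover. By the Chevalley–Weil theorem, we may enlarge $k$ so that the cover and these components are defined over $k$, and so that $\mathcal R$ lifts.

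Locally, $\overline Z'$ is an abelian quotient of a Kummer cover of a polydisc. It is thus Cohen–Macaulay, and $\phi^*D_i$ is a disjoint union of Cartier divisors $D_{ij}$ with irreducible supports. These divisors intersect properly. For split $D_i$, each $D_{ij}$ has degree at most $\deg\phi/r$ over $D_i$.

Choose a very ample divisor $A$ on $\overline Z$ such that $A-L$ and all $A+D_i$ are base point free. For $0\le e<bm$,
$$\mathcal O(m\phi^*L-eD_{ij})|_{D_{ij}}=\phi^*\mathcal O(mL-eD_i)|_{D_{ij}}\hookrightarrow\phi^*\mathcal O((b+1)mA)|_{D_{ij}} .$$
So for split $D_i$ and $e\le bm$,
$$h^0(m\phi^*L-eD_{ij})\ge\deg\phi\cdot\Big(\frac{L^q}{q!}-\frac Cr\Big)m^q-o(m^q),$$
where $C$ does not depend on the cover. For large $r$, it follows that $\beta(\phi^*L,D_{ij})\ge b/2$.

On integral points, $m_S(x,D_i)=h_{D_i}(x)+O(1)$. Outside a proper closed subset, the theorem of Ru and Vojta with $\epsilon=1$ gives
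$$\frac b2\sum_{D_i\text{ split}}h_{D_i}\le2h_L+O(1)\le2(\max c_i)\sum_{D_i\text{ split}}h_{D_i}+O(1).$$
So $h_L$ is bounded there. Since $L$ is big, Northcott's theorem finishes the proof. $\square$

4.2. **A reduction.** By [22], for a suitable prime $\ell$, the stack of smooth hypersurfaces over $\mathbb Z[1/\ell]$ has a finite étale cover by an affine scheme $M^{[\ell]}$.

A hypersurface with good reduction outside $S$ defines an $S$-integral point of the stack. By Hermite's theorem, all these points lift to integral points of $M^{[\ell]}$ over one finite Galois extension $k'/k$, with respect to the places above $S$ and $\ell$.

Hypersurfaces with the same lift are $k'/k$-forms of one another. There are finitely many such forms, because the automorphism groups are finite. So it suffices to prove that the set of lifts is finite.

4.3. **Proof of Theorem 2.1.** Suppose that the lifts of the hypersurfaces in the theorem form an infinite set. Let $Z_0\subset M^{[\ell]}_{k'}$ be a positive dimensional component of its Zariski closure.

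Choose a projective closure of $Z_0$, and a resolution $\overline Z$ of it that maps to $\overline{M'}$. Let $L$ be the pullback of the hyperplane at infinity. We arrange that $L$ has simple normal crossing support, and we enlarge $k'$ so that its components are geometrically irreducible. Then $L$ is nef and big, and $Z=\overline Z-\operatorname{Supp}L$ carries a dense set $\mathcal R$ of integral points coming from our hypersurfaces. Since $M^{[\ell]}\to M$ is finite, $Z\to M$ has a pole along every component of $L$.

Let $D$ be a non-split component. By Propositions 2.3, 3.3, 3.4, 3.6 and 3.7, a very general point of $D$ is the limit of an exceptional degeneration. So $D$ maps into $W'$.

For $v\in S$, the moduli points lie in the compact set $\overline{M'}(k_v)-\Omega_v$, which does not meet $W'$. For $v\notin S$, they are integral, so they lie in a compact subset of $M'(k_v)$. Thus the local Weil functions of $D$ at the places above $S$ and $\ell$ are bounded on $\mathcal R$. By integrality, $h_D$ is bounded on $\mathcal R$.

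Proposition 4.1 now shows that $\mathcal R$ is not dense, a contradiction. $\square$

4.4. **Proof of Theorem 1.1 and Corollary 1.2.** In an exceptional degeneration, $X$ is klt and $K_{\mathcal X}$ is relatively ample, so $X$ is the stable limit. Taking $M'=M$ therefore gives $W'\subset W$, and Theorem 1.1 follows from Theorem 2.1. For Corollary 1.2, the set $W'$ is empty, and we may take every $\Omega_v$ to be empty. $\square$
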